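\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\BR}{\mathbb R}
\newcommand{\BP}{\mathbb P}
\newcommand{\BE}{\mathbb E}
\newcommand{\CB}{\mathcal B}
\newcommand{\CH}{\mathcal H}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CN}{\mathcal N}
\newcommand{\pl}{\partial}
\newcommand{\vr}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\dt}{\delta}
\newcommand{\lb}{\lambda}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dev}{\operatorname{dev}}

\title{The Pearcey process for interacting random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Consider $n$ random walks of $N$ steps which stay ordered, repel their neighbors, and travel from the origin to several targets. No determinantal formula is known for such paths. We show that wherever the cloud splits in two, the paths converge to the Pearcey process, even when $n$ is proportional to $N$. For Gaussian steps this holds at every density $n/N$ and for every bounded convex repulsion of finite range, although neither the free energy nor the limit shape is known explicitly. For steps with a general uniformly convex potential of bounded second derivative, it holds whenever $n/N$ is below a positive constant.
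\end{abstract}

\section{Introduction}

Consider $n$ ordered paths $x_1(s)\le\dots\le x_n(s)$ in $\BR$, defined at integer times $0\le s\le N$ and interpolated linearly, with prescribed end points and probability density
\begin{equation}\label{model}
\frac1Z\exp\Big(-\sum_{i,s}V\big(x_i(s)-x_i(s-1)\big)-\sum_{i,s}W\big(x_{i+1}(s)-x_i(s)\big)\Big).
\end{equation}
We call this an \emph{ensemble}, and we always assume the following.
\begin{itemize}
\item $V$ is $C^2$ with $\kappa^{-1}\le V''\le\kappa$, and the step distribution, proportional to $e^{-V}$, has mean $0$ and variance $1$.
\item $W=+\infty$ on $(-\infty,0)$. On $[0,\infty)$ it is finite, convex and of bounded support.
\end{itemize}
If $W=0$ on $[0,\infty)$, these are random walk bridges conditioned to stay in order. The main case is, for fixed $\beta_1<\dots<\beta_d$,
\begin{equation}\label{targets}
\text{all }x_i(0)=0,\qquad n_j\text{ paths end at }\beta_j\sqrt{nN},\qquad n_j/n\to\vr_j>0 .
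\end{equation}

For Brownian motions conditioned never to meet, the Karlin--McGregor formula makes this problem determinantal. The cloud splits at a cusp, where one finds the kernel of Br\'ezin and Hikami \cite{BH}; see also \cite{BK}. Tracy and Widom \cite{TW} obtained the time-dependent limit for two symmetric targets, and Adler, Orantin and van Moerbeke \cite{AOvM} did so for any two targets and any proportions. The same limit has since been found for Dyson's Brownian motion with general initial data \cite{NV}, for lozenge tilings of polygons \cite{HYZ}, and, at a single time, for Wigner-type matrices \cite{EKS}.

The path models in this list are all determinantal. The walks (\ref{model}) can jump over one another, so the Karlin--McGregor argument fails, even for Gaussian steps. Earlier work on general steps approximates the whole system by Brownian motions. This gave the Tracy--Widom law for very slowly growing $n$ \cite{BS}, and the Airy line ensemble for $n=N^a$, $a<3/50$ \cite{DFW}. The authors of \cite{DFW} point out that their approximation could also be used at a cusp. When $n$ is proportional to $N$, however, typical neighbors are only a few steps apart, and there is no such approximation. In this paper we show that the Pearcey process appears nevertheless.

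The \emph{Pearcey process} $\mathcal P(t)$ is the determinantal process with extended kernel
\begin{equation}\label{kernel}
\begin{split}
K^{\mathcal P}_{s,t}(x,y)={}&-\frac1{4\pi^2}\int_{\mathcal C}dv\int_{-i\infty}^{i\infty}du\,
\frac{e^{-u^4/4+tu^2/2-uy}}{e^{-v^4/4+sv^2/2-vx}}\,\frac1{u-v}\\
&-\frac{\mathbb I(s<t)}{\sqrt{2\pi(t-s)}}\,e^{-\frac{(x-y)^2}{2(t-s)}},
\end{split}
\end{equation}
where $\mathcal C$ runs from $\pm\infty e^{i\pi/4}$ to $0$ and from $0$ to $\pm\infty e^{-i\pi/4}$.

Fix $1\le j<d$, and relabel the paths by the half-integers $k=i-(n_1+\dots+n_j)-\frac12$. Let $\sigma(v)^2$ be the variance of the exponentially tilted step distribution with mean $v$; for Gaussian steps $\sigma=1$. A \emph{frame} is a deterministic quadruple $F=(s_0,x_0,v,T)$, and the paths seen in this frame are
\[
X^F_k(t)=\frac{x_k(s_0+Tt)-x_0-vTt}{\sigma(v)\sqrt T}.
\]

\begin{theorem}\label{T1}
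Consider (\ref{model}) and (\ref{targets}), with $n\to\infty$ and $n/N\to\alpha\in[0,\infty)$. Assume that
\begin{itemize}
\item[(a)] the steps are Gaussian, and $\alpha$ is arbitrary; or
\item[(b)] $V$ is arbitrary, and $\alpha<\alpha_0$, where $\alpha_0>0$ depends on $V$, $W$, the $\beta_i$ and the $\vr_i$.
\end{itemize}
Then for each $j$ there are frames $F=F_n$, with $T\asymp N/\sqrt n$ and with $s_0/N$ in a compact subset of $(0,1)$, in which the paths converge to the Pearcey process. That is, for all $t_1<\dots<t_m$ the point processes $\{X^F_k(t_i)\}_k$ converge jointly in law to the $\mathcal P(t_i)$. In particular, for finite unions $E_i$ of bounded intervals,
\[
\lim_{n\to\infty}\BP\Big(\bigcap_{1\le i\le m}\big\{\text{all }X_k^F(t_i)\in E_i^c\big\}\Big)
=\det\Big(I-\big(\chi_{E_i}K^{\mathcal P}_{t_i,t_l}\chi_{E_l}\big)_{1\le i,l\le m}\Big).
\]
\end{theorem}

Theorem \ref{T1} rests on a local criterion, in which the end points play no role. The saddle point equation of (\ref{kernel}) is $x=tw-w^3$. With $w=a+ib$, $b\ge0$, it defines the \emph{standard cusp} $x=\Gamma(y,t)$, where $y$ is the label of the path:
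\begin{equation}\label{cusp}
y=\frac2\pi ab^3,\qquad t=3a^2-b^2,\qquad \Gamma=2a(a^2+b^2).
\end{equation}
Let $\CB_r$ be the set of $(y,t)$ with $|w|\le r$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability smaller than any power of the large parameter at hand.

\begin{theorem}\label{T2}
For every sufficiently small $\dt>0$ there is an $\ell_0$ with the following property. Take a sequence of ensembles with arbitrary end points, frames $F$, and radii $r_0\to\infty$ with $\sqrt T/r_0\ge\ell_0$. Suppose that w.o.p.
\[
|X_k^F(t)-\Gamma(k,t)|\le\dt r_0^3\qquad\text{for }(k,t)\in\CB_{r_0}.
\]
Then the paths converge to the Pearcey process in frames $F'$ which satisfy $|\log(T'/T)|\le C\dt$ and $|s_0'-s_0|\le C\dt r_0^2T$.
\end{theorem}

Since $\Gamma$ has size $r_0^3$ on $\CB_{r_0}$, a fixed relative error on one large scale is enough. The reason is that the density vanishes at the cusp, so that the walks become more Brownian each time one zooms in. For Theorem \ref{T1}(a) we must prove, in addition, that the unknown limit shape has a standard cusp.

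\medskip\noindent\underline{\it Remark:} The frames are not explicit, and non-Gaussian steps at high density remain open. Several ideas below come from elsewhere. The iteration is modeled on Savin's treatment of flat solutions of elliptic equations \cite{Sa}. Section \ref{S6} adapts Serrin's planar proof of the Harnack inequality \cite[Ch.~3]{GT}. Comparing two samples after a shift of labels is in the spirit of Sheffield \cite{Sh}. Squeezing the paths between solvable ones follows \cite{AH1,HYZ}, and Lemma \ref{kato} is a macroscopic relative of the gap monotonicity of Aggarwal and Huang \cite{AH2}.

\section{Ordered random walks on $\BR$, forced to several points}

A \emph{site} is a pair $(k,s)$. Two sites are adjacent if they differ by one unit in one coordinate, and $\pl D$ denotes the sites outside $D$ which are adjacent to it. Given the values outside $D$, the law on $D$ depends only on the values on $\pl D$. Missing paths are placed at $\pm\infty$. The convexity of $V$ and $W$ has three standard consequences.

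\smallskip
\textbf{(M)} If two boundary conditions satisfy $c_1\le\xi'-\xi\le c_2$, with $c_i\in[-\infty,\infty]$, then the two laws can be coupled so that these inequalities hold everywhere. One runs the two heat-bath chains with the same randomness. The same is true for non-intersecting Brownian bridges; compare \cite{CH}.

\textbf{(F)} Let $l\ge0$. If $x\in A$ and $x'\in A'$ imply $(\min(x_k,x'_{k+l}))_k\in A''$, then $\BP(A)\BP(A')\le\BP(A'')$. Indeed, replacing each pair $(x_k,x'_{k+l})$ by its minimum and maximum preserves the end points and does not decrease the product of the densities. Apply the four functions theorem \cite{KR} with the unpaired paths held fixed, and then integrate these out.

\textbf{(C)} The law of the increments is uniformly log-concave on a convex set. It therefore satisfies the logarithmic Sobolev inequality, Talagrand's transport inequality and Gaussian concentration, with constants depending only on $\kappa$ \cite{BGL}. A maximum over sites of $|x_k(s)-\ga_k(s)|$, with $\ga$ deterministic, is a $\sqrt N$-Lipschitz function of the increments.

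\smallskip
Bridges are unchanged by exponential tilting. Hence subtracting $vs$ from all paths and dividing by $\sigma(v)$ gives an ensemble of the same kind, with $\kappa^2$ in place of $\kappa$. Outside Section \ref{S5}, constants depend on $V,W$ only through $\kappa$ and the range of $W$, so they are uniform in $v$.

Let $\dev$ be the maximal distance between a single bridge of $M$ steps and its chord. For $\rho\ge C$,
\begin{equation}\label{tube}
\BP(\dev>\rho)\le Ce^{-c\rho^2/M},\qquad \BP(\dev\le\rho)\ge e^{-CM/\rho^2}.
\end{equation}
To see this, tilt so that the chord is horizontal. A sum of $M$ centered steps, divided by $\sqrt M$, has a density $e^{-U}$ with $c\le U''\le C$. The lower bound is Pr\'ekopa's theorem, and the upper bound follows by shifting all steps equally. This density is thus bounded above, and bounded below on compact sets. Each half of the bridge therefore has a bounded density with respect to the free walk, which gives the first estimate, also for end points $O(\sqrt M)$ apart. For the second, cut time into blocks of length $c\rho^2$, keep the walk within $\sqrt c\,\rho$ of the chord at the cuts, and use the first estimate on each block. The proof also covers centered steps whose tilt depends on time, when the two end points are equal.

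\begin{lemma}[Maximum principle]\label{maxp}
Let $x,x'$ be ensembles, $\Lambda$ a finite set of sites interior to both, and $\ga^\pm$ deterministic. Suppose that $\ga^-\le x'\le\ga^+$ on $\Lambda\cup\pl\Lambda$ with probability at least $1-\eta$. Then, with probability at least $1-2\eta$, every $D\subset\Lambda$ with $x\le\ga^-$ on $\pl D$ has $x\le\ga^+$ on $D$. The analogous lower bound also holds.
\end{lemma}

\begin{proof}
The union $D^*$ of all such $D$ again has $x\le\ga^-$ on its boundary, and the event $\{D^*=D\}$ depends only on the values outside $D$. Condition on this event and on these values. By (M), $x$ is then dominated on $D$ by $x'$ conditioned on $x'\ge\ga^-$ on $\pl D$. So it exceeds $\ga^+$ with probability at most $\eta/(1-\eta)$.
\end{proof}

\begin{lemma}\label{width}
Let $m\le cN$ paths lie beneath a fixed convex path $\psi$ and have the same end points as $\psi$. Then the lowest path satisfies $\BE\max_s(\psi-x)\le C\sqrt{mN}$.
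\end{lemma}

\begin{proof}
Subtract $\psi$. The $s$-th step then has a density proportional to $e^{-\vartheta_s\xi}f_s(\xi)$, where $f_s$ is centered and $\vartheta_s$ is the tilt producing the mean $\psi(s)-\psi(s-1)$. As $\vartheta_s$ increases with $s$, summation by parts turns the product of the exponentials into an increasing function of the paths. By the FKG inequality, dropping it lowers the paths. So let $\psi=0$, let the steps be centered, and let $\omega(m)$ be the expected depth.

Put $\rho=\sqrt{N/m}$, and lower both ends of the $i$-th path from the top to $-3i\rho$. By (\ref{tube}), the density with respect to independent bridges is now at most $e^{Cm^2}$, and Jensen's inequality gives $\BE\sum\dev_i^2\le CNm^2$. Some path among the lowest $\lceil m/2\rceil$ has $\dev^2\le\frac2m\sum\dev_i^2$. Hence the highest of these paths has a depth $Y$ with $\BE Y\le C\sqrt{mN}$. Condition on that path, and lower it to $-\max(Y,3m\rho)$, together with the end points beneath it. This gives $\omega(m)\le C\sqrt{mN}+\omega(\lceil m/2\rceil-1)$, and one iterates.
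\end{proof}

By (M) and Markov's inequality, we get the following in any ensemble, on any time interval of at most $N$ steps. Outside an event of probability $1/100$,
\begin{equation}\label{outlier}
\left.\begin{array}{l}x_{k+m}\ge\psi\text{ throughout}\\ x_k\ge\psi\text{ at both ends}\end{array}\right\}
\Longrightarrow\ x_k\ge\psi-C\sqrt{mN}\ \text{ throughout}.
\end{equation}
The symmetry $(k,s,x)\mapsto(-k,-s,-x)$ of (\ref{model}) gives the mirror statement for concave $\psi$.

The last tool is a rough comparison with Brownian motions, proved in Section \ref{S7}.

\begin{proposition}\label{coupling}
Suppose the end points are $O(\sqrt{nN})$, and put $\vr=C(n/N)^c$. The ensemble can be coupled to non-intersecting standard Brownian bridges $B_i$ with the same end points so that, with probability at least $1-\vr$, all but at most $\vr n$ labels satisfy $\max_s|x_i(s)-B_i(s)|\le\vr\sqrt{nN}$.
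\end{proposition}

\section{The spectral curve and the standard cusp}

The map $w\mapsto(y,t)$ in (\ref{cusp}) takes the two closed quadrants onto the half-planes $\pm y\ge0$, with H\"older continuous inverses. We regard $a,b$ as functions of $(y,t)$. Then $b$ and $|a|$ are continuous everywhere, whereas $a$ and $\Gamma$ jump across the \emph{slit} $\{y=0,\ t>0\}$. One checks
\begin{equation}\label{ids}
\Gamma(r^4y,r^2t)=r^3\Gamma(y,t),\quad\Gamma_t=a,\quad\Gamma_y=\pi/b,\quad|\pl_y(b^4)|\le\pi .
\end{equation}
For fixed $t$, the function $b$ increases with $|y|$, and $b^3/|y|$ decreases.

\begin{lemma}\label{start}
For the end points (\ref{targets}) there is a frame $F$, with $T\asymp N/\sqrt n$ and $s_0/N$ bounded away from $0$ and $1$, such that the following holds. If $\vr=n/N+1/n$, $\vr^c\le\rho^4\le c$ and $r=\rho n^{1/4}$, then w.o.p.
\[
|X^F-\Gamma|\le Cr^3(\rho^c+\rho^{-3}\vr^c)\qquad\text{on }\CB_r .
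\]
\end{lemma}

\begin{proof}
Measure labels, time and space in units of $n$, $N$ and $\sqrt{nN}$. At time $t$ the Brownian bridges are the eigenvalues of $t\operatorname{diag}(\beta)+\sqrt{t(1-t)}\,\mathrm{GUE}$. Pastur's equation reads
\[
x=t\zeta+(1-t)S(\zeta),\qquad S(\zeta)=\sum_i\frac{n_i/n}{\zeta-\beta_i}.
\]
With $w=\zeta-S$ and $R=-S$ it becomes $x=tw-R$. The density is $\im w/\pi$, taken at the root $\zeta$ in the upper half-plane. The mass between the $j$-th gap and $x$ is
\[
y=\pi^{-1}\im\Big(xw-tw^2/2+\int R\,dw\Big),
\]
with the integral starting in $(\beta_j,\beta_{j+1})$. Indeed, this expression has the right $x$-derivative and is locally constant for real $\zeta$. Let $x=\ga^{\rm Br}(y,t)$ be the inverse function.

On $(\beta_j,\beta_{j+1})$, $w$ increases with $\zeta$, and the boundary of the gap is $t=dR/dw=-S'/(1-S')$, with slope $w$. The function $-S'$ has positive second derivative and blows up at both ends. So $t$ has a unique, nondegenerate minimum $t_0\in(0,1)$, say at $w=v_0$. The upper boundary of the gap is convex on $[t_0,1]$ and ends at $\beta_{j+1}$. The lower one is concave and ends at $\beta_j$.

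Put $w-v_0=\omega=a+ib$ and $\mu=R'''(v_0)/6>0$. Expanding gives
\begin{gather*}
t-t_0=\mu(3a^2-b^2)+O(|\omega|^3),\qquad y=b^3\big(\tfrac2\pi\mu a+O(|\omega|^2)\big),\\
x-x_0-v_0(t-t_0)=2\mu a|\omega|^2+O(|\omega|^4).
\end{gather*}
By the H\"older continuity of the inverse of (\ref{cusp}),
\begin{equation}\label{zoom}
\ga^{\rm Br}(y,t_0+t)=x_0+v_0t+\mu\Gamma(y/\mu,t/\mu)+O(\rho^{3+c})\qquad\text{on }\CB_{C\rho}.
\end{equation}
This defines the frame, with $T=N\sqrt{\mu/n}$, $v=v_0\sqrt{n/N}$ and $\sigma(v)=1+O(\sqrt\vr)$.

By the usual resolvent estimates for the deformed GUE \cite[Ch.~2]{PS}, the empirical measure of the Brownian bridges is w.o.p.\ within L\'evy distance $n^{-c}$ of Pastur's law, uniformly in $t\in[0,1]$. Proposition \ref{coupling} then gives, with probability at least $0.9$ and with $\vr_1=C\vr^c$,
\[
\ga^{\rm Br}(y-\vr_1,t)-\vr_1\le x_{ny}\le\ga^{\rm Br}(y+\vr_1,t)+\vr_1 .
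\]
This suffices unless the shift by $\vr_1$ crosses the slit. For those paths apply (\ref{outlier}) on $[t_0,1]$, with $k=\frac12$ and $m=\lceil\vr_1n\rceil$. Take for $\psi$ the upper boundary of the gap, lowered by $C\vr_1^{3/4}$; the condition at $t_0$ follows from (\ref{zoom}). The lower side is treated in the same way. This proves the bound with probability $3/4$, and (C) makes the probability overwhelming.
\end{proof}

The next statement provides ensembles, with the same $V$ and $W$, to be used in Lemma \ref{maxp}.

\begin{proposition}\label{comp}
There are constants $c_1,C_1>0$ such that the following holds for any frame $F$, when $r$ and $\ell=\sqrt T/r$ are large.
\begin{itemize}
\item[(i)] There is an ensemble with $|Y^F-\Gamma|\le r^3\min(\ell,r)^{-c_1}$ on $\CB_{2r}$, w.o.p.\ in $r$.
\item[(ii)] If $\ell\ge r^{C_1}$, there is an ensemble with $|Y^F-\Gamma|\le r^\vr/b$ on $\CB_{2r}$, w.o.p.\ for every $\vr>0$. With probability $1-O(r^{-10})$ it is within $r^{-10}$, on $\CB_{2r}$, of a process $B$ whose law depends only on $r$ and which converges to the Pearcey process as $r\to\infty$.
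\end{itemize}
\end{proposition}

\begin{proof}
By tilting, assume $v=0$. Take $n'$ paths, split equally between the targets $\pm1$, with a lifetime $N'\asymp T\sqrt{n'}$. Place them so that the frame of Lemma \ref{start} is $F$. Rounding the initial and final times changes $t$ by $O(1/T)$, which is negligible below.

For (i), apply Lemma \ref{start} with $n'\approx(2r/\rho)^4$, where $\rho$ is a small negative power of $\min(\ell,r)$. Here $n'/N'\asymp(\rho\ell)^{-2}$.

For (ii), let $n'$ be a large power of $r$, and let $B$ be the corresponding Brownian bridges in their frame. They converge to the Pearcey process by \cite{TW} or \cite[Theorem 1.1]{AOvM}. By (\ref{zoom}), their quantiles are within $r^{-10}$ of $\Gamma(k,t)$ on $\CB_{3r}$.

We use the rigidity theorem \cite[Corollary 2.6]{EKS}. It states that the eigenvalue attached to a point $\tau$ inside the support is w.o.p.\ within $n'^\vr\eta(\tau)$ of $\tau$, where $[\tau-\eta,\tau+\eta]$ has mass $1/n'$. Its hypotheses hold uniformly near the cusp, since $\zeta$ stays away from the poles there. The scale $\eta$ is at most the distance to the next quantile away from the gap. In our units this is at most $\pi/b+2r^{-10}$. A fine net of times and Weyl's inequality give $|B-\Gamma|\le r^\vr/b$ w.o.p.

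For large $C_1$, Proposition \ref{coupling} has no exceptional labels and gives the stated coupling. Hence $\max b\,|Y^F-\Gamma|\le2r^\vr$ with probability at least $3/4$. This is a seminorm of a log-concave vector. By Borell's lemma \cite{Bo}, it exceeds $r^{2\vr}$ with probability at most $e^{-cr^\vr}$.
\end{proof}

The bound in (ii) will be used in two forms:
\begin{equation}\label{twoforms}
|Y^F-\Gamma|\le Cr^{1/3+\vr},\qquad\Gamma(k-m,t)\le Y_k^F(t)\le\Gamma(k+m,t)\quad\text{if }m^{2/3}\ge r^\vr .
\end{equation}
The first holds because $|a|b^3\ge\pi/4$ at every site. The second holds because changing $k$ by at most $m$ multiplies $b$ by at most $(1+2m)^{1/3}$.

\section{Proof of Theorem \ref{T2}}

\subsection{Linearization about the cusp}

Given a frame $F$ and a radius $r$, put $\ell=\sqrt T/r$ and
\[
\hat X(y,t)=r^{-3}X^F_{r^4y}(r^2t).
\]
For an integer $m\ge0$, we call the paths \emph{$(\dt,m)$-flat} on a set if, at all its sites,
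\[
\Gamma(y-mr^{-4},t)-\dt\le\hat X(y,t)\le\Gamma(y+mr^{-4},t)+\dt .
\]
Put $h_0=1/b$ and $h_i=\im(w^i)/b$, so that $h_1=1$, $h_2=2a$, $h_3=3a^2-b^2$ and $h_4=4a(a^2-b^2)$. For small $\lb\in\BR^4$, (\ref{ids}) gives, uniformly on $\CB_2$,
\begin{equation}\label{lin}
\Gamma_\lb(y,t):=\lb_1+\lb_3t+e^{-\lb_4}\Gamma\big(y,e^{2\lb_4}(t+2\lb_2)\big)=\Gamma+\sum_{i=1}^4\lb_ih_i+o(|\lb|).
\end{equation}
Up to an error $O(|\lb|/\ell)$, this is the standard cusp of a neighboring frame $F_\lb$, with parameters
\[
s_0-2\lb_2r^2T,\qquad v+\sigma(v)\lb_3/\ell,\qquad e^{-2\lb_4}T .
\]
The error comes from the change in $\sigma(v)$.

Let $\CQ$ be the span of $h_0,\dots,h_4$. Let $\Omega$ be the half-disc $\{|w|<1,\ b>0\}$, and put $\Omega_\vr=\{|w|\le1-\vr,\ b\ge\vr\}$. Let $\CH$ be the set of functions $h$ on $\Omega$ with $|h|\le1$ and $bh$ harmonic. It is compact under locally uniform convergence. The following deterministic statement is proved in Section \ref{S6}.

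\begin{lemma}\label{compact}
For every $\vr>0$ there are $\vr'>0$ and a finite set $\CQ_0\subset\CQ$ with the following property. Let $u$ be a function on a rectangular $(y,t)$-grid of mesh at most $\vr'$, with $|u|\le1+\vr'$ on $\Omega_{\vr'}$. Suppose that
\begin{equation}\label{approxmax}
\max_D\pm(u-q)\le\max_{\pl D}\pm(u-q)+\vr'
\end{equation}
whenever $q\in\CQ_0$ and $D\cup\pl D\subset\Omega_{\vr'}$. Then $|u-h|\le\vr$ on $\Omega_\vr$ for some $h\in\CH$.
\end{lemma}

\subsection{One step of the iteration}

\begin{proposition}\label{step}
There are constants $\theta\in(0,\frac1{10})$, $\dt_0>0$ and $M$ with the following property. Let $r,\ell\ge M$ and
\[
M(m+m_0+1)r^{-4}\le\dt\le\dt^*\le\dt_0 .
\]
Assume, each time with probability at least $1-\eta$, that
\begin{itemize}
\item the paths are $(\dt,m)$-flat and $(\dt^*,0)$-flat on $\CB_1$;
\item in each frame $F_\lb$, $|\lb|\le\frac1{100}$, some ensemble is $(\dt/M,m_0)$-flat on $\CB_2$, and some ensemble is $(\dt^*/M,0)$-flat on $\CB_2$.
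\end{itemize}
Then there is a deterministic $\lb$, $|\lb|\le4\dt$, such that, for the frame $F_\lb$ and the radius $\theta r$, the paths are $(\sqrt\theta\,\dt,m+2m_0)$-flat and $(\sqrt\theta\,\dt^*,0)$-flat on $\CB_1$, with probability at least $1-M\eta$.
\end{proposition}

\begin{proof}
We choose $\theta$ first, and $M,\dt_0$ last. The symbol $o(1)$ refers to $M\to\infty$, $\dt_0\to0$. Put $u=(\hat X-\Gamma)/\dt$. Then $|u|\le1+o(1)$ on compact subsets of $\Omega$.

\smallskip
\textbf{(i)} \emph{$u$ is close to $\CH$.} Let $q=\sum_0^4q_ih_i$. Take the comparison ensemble for $\lb=\dt(q_1,\dots,q_4)$, and shift its labels by the integer nearest to $\dt q_0r^4/\pi$. By (\ref{ids}) and (\ref{lin}), it is within $o(\dt)$ of $\Gamma+\dt q$ on compact subsets of $\Omega$. Add to $q$ the constants of a fine finite net, and apply Lemma \ref{maxp} to each. This gives (\ref{approxmax}). Thus, for any fixed $\vr$, the function $u$ is within $\vr$ of $\CH$ on $\Omega_\vr$, with probability at least $1-C_\vr\eta$.

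\smallskip
\textbf{(ii)} \emph{The element of $\CH$ is deterministic.} Put $\vr_1=\theta^4$. We claim that for small $\vr$ the following holds. If $h,h'\in\CH$ and $h-h'\ge\vr_1$ somewhere in $\Omega_{\vr_1}$, then
\[
h''=\min\big(h,\ h'+\vr_1^2/(2b)\big)
\]
has distance more than $4\vr$ from $\CH$ on $\Omega_{2\vr}$. Otherwise compactness gives such a pair with $h''\in\CH$. But $h''=h$ for small $b$, and so $h''=h$ everywhere by analyticity. This fails at the point of $\Omega_{\vr_1}$ where $h-h'\ge\vr_1$.

Take $\vr\le\vr_1/2$ and a finite $\vr$-net of $\CH$ on $\Omega_\vr$. For $h$ in the net, let $A_h$ be the event that $|u-h|\le2\vr$ on $\Omega_\vr$. By (i), these events cover all but probability $C\eta$. Apply (F) with $l\approx\dt\vr_1^2r^4/(2\pi)$. The minimum of a configuration in $A_h$ and a shifted configuration in $A_{h'}$ has its $u$ within $3\vr$ of $h''$ on $\Omega_{2\vr}$. For pairs as in the claim, (i) therefore gives $\BP(A_h)\BP(A_{h'})\le C\eta$. Choose the most likely $h$, and use this inequality in both orders. We obtain
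\[
|u-h|\le2\theta^4\quad\text{on }\Omega_{\theta^4},\qquad\text{with probability at least }1-C\eta .
\]

By odd reflection of $bh$, we have $h=\sum_{i\ge1}p_ih_i$ with $|p_i|\le2$. Put $P=\sum_1^4p_ih_i$ and $\lb=\dt(p_1,\dots,p_4)$. Since $|h_i|\le i|w|^{i-1}$, there is an absolute constant $K$ with $|P|\le K$ on $\CB_1$ and
\begin{equation}\label{bulk}
|u-P|\le K\theta^4\qquad\text{for }|w|\le4\theta,\ b\ge\theta^4 .
\end{equation}

\smallskip
\textbf{(iii)} \emph{Extension to the edge of the gap.} Let $D=\{|a|\le3\theta,\ b\le\theta^3\}$. For $|a_0|\le2\theta$ put
\[
q=P+(K+1)\theta^{-2}\big(3(a-a_0)^2-b^2\big)+(2K+2)\theta^4 .
\]
This lies in the span of $h_1,\dots,h_4$. We have $q\ge2$ on the sides $|a|=3\theta$ of $D$, and $q\ge P+(K+1)\theta^4$ on the side $b=\theta^3$. Every site of $\pl D$ is within $o(1)$ of these sides, because $|a|$ and $b$ are continuous across the slit. For the same reason this remains true after a shift of the label by $m$.

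Take the comparison ensemble attached to $\dt q$, with labels shifted by $m+m_0$. It lies between
\[
\ga^-=(\Gamma+\dt q)(y+mr^{-4},t)-o(\dt)\quad\text{and}\quad\ga^+=(\Gamma+\dt q)(y+m'r^{-4},t)+o(\dt),
\]
where $m'=m+2m_0$. On $\pl D$ we have $\hat X\le\ga^-$, by flatness near $|a|=3\theta$ and by (\ref{bulk}) near $b=\theta^3$. Lemma \ref{maxp} gives $\hat X\le\ga^+$ on $D$.

Let $a_0$ run through a net of mesh $\theta^3$, and at each site use the $a_0$ nearest to $a(y+m'r^{-4},t)$. Together with (\ref{bulk}), this gives
\[
\hat X(y,t)\le\Gamma_\lb(y+m'r^{-4},t)+K'\theta^4\dt\qquad\text{on }\CB_{2\theta},
\]
with $K'$ absolute. The lower bound is proved in the same way.

The argument applies unchanged with $\dt,u,P,m,m_0$ replaced by $\dt^*$, $u\dt/\dt^*$, $P\dt/\dt^*$, $0$, $0$, and it produces the same $\lb$. Passing to $F_\lb$ and to the radius $\theta r$ multiplies the errors by at most $2\theta^{-3}$. It remains to choose $\theta$ with $2K'\theta\le\sqrt\theta$.
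\end{proof}

\subsection{The iteration}\label{iter}

Put $r_i=\theta^ir_0$. The errors $\dt_i$ below have sum $O(\dt)$. So the frames obey the bounds stated in Theorem \ref{T2}, and $\ell_i\ge c\ell_0\theta^{-i}$. Choose $c_2>0$ so small that $\ell_i\ge2r_i^{C_1}$ once $r_i\le\rho:=r_0^{c_2}$.

\emph{First stage: $r_i>\rho$.} Take $m=m_0=0$ and $\dt_i=\dt_i^*=\dt\theta^{c_3i}$, with $0<c_3<\min(\frac12,c_1c_2)$. If $\ell_0$ and $r_0$ are large, Proposition \ref{comp}(i) provides the comparison ensembles at every step.

\emph{Second stage: from $\rho$ down to $r\asymp\rho^{1/10}$.} Take $m_0=\lceil\rho^{1/10000}\rceil$ and
\[
\dt_{i+1}=\max\big(\sqrt\theta\,\dt_i,\ r_{i+1}^{-7/2}\big),\qquad\dt^*_{i+1}=\max\big(\sqrt\theta\,\dt_i^*,\ r_{i+1}^{-5/2}\big).
\]
Now (\ref{twoforms}) provides the comparison ensembles.

There are $O(\log r_0)$ steps, so the probability of failure is multiplied only by a power of $r_0$. Let $X$ denote the paths in the last frame. Then w.o.p., on $\CB_r$ and with $m\le r^{1/100}$,
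\begin{equation}\label{final}
\Gamma(k-m,t)-r^{-1/2}\le X_k(t)\le\Gamma(k+m,t)+r^{-1/2},\qquad|X-\Gamma|\le r^{1/2}.
\end{equation}

\subsection{Identification of the limit}

Let $D=\{|a|\le r/2,\ b\le r^{1/4}\}$ and $q(t)=2r^{-1/6}+r^{-2/3}t$. There are two kinds of s$\mathrm{ites}$ in $\pl D$.
\begin{itemize}
\item If $b=(1+o(1))r^{1/4}$, then $q\ge(1-o(1))r^{-1/6}$, because $t\ge-b^2$. By (\ref{ids}) and (\ref{final}), $|X-\Gamma|\le r^{-1/5}$.
\item Otherwise $|a|\ge r/2$ and $t\ge r^2/2$. Then $q\ge r$, while $|X-\Gamma|\le r^{1/2}$.
\end{itemize}
So $|X-\Gamma|=o(q)$ on $\pl D$, and the ensemble of Proposition \ref{comp}(ii) satisfies the same bound.

Let $Y^\pm$ be that ensemble for the two frames obtained by adding $\pm q$. W.o.p.\ $Y^-\le X\le Y^+$ on $\pl D$. By resampling with (M), we may assume that this holds on $D$ as well. Hence there are two copies $B^\pm$ of $B$ such that, with probability $1-O(r^{-10})$,
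\[
B^--q-r^{-9}\le X\le B^++q+r^{-9}\qquad\text{on }D .
\]

Fix $t$, and let $|k|\le r^{1/10}$. The variables $B_k^\pm(t)$, truncated at $\pm r$, have the same mean. Their difference is at least $-Cr^{-1/6}$, outside an event of probability $O(r^{-10})$. Its $L^1$ norm is therefore $O(r^{-1/6})$. Summing over $k$ gives
\[
\max_{|k|\le r^{1/10}}|X_k(t)-B_k^+(t)|\longrightarrow0\qquad\text{in probability}.
\]
At the two ends of this range of labels, $B_k^+(t)\to\pm\infty$. So the other paths leave every bounded set. Since $B^+$ converges to the Pearcey process, so does $X$. This proves Theorem \ref{T2}.\qed

\section{Proof of Theorem \ref{T1}}\label{S5}

In case (b), fix $\dt$ as in Theorem \ref{T2}. In Lemma \ref{start} choose first $\rho$ and then $\alpha_0$ so small that the error is at most $\dt r^3$, and that $\sqrt T/r\asymp\rho^{-1}\sqrt{N/n}$ exceeds $\ell_0$. Then Theorem \ref{T2} applies.

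From now on the steps are Gaussian and $\alpha>0$. Labels, time and space are all measured in units of $N$. The labels fill an interval $I=[-y_-,y_+]$, and the targets form a step function $f$ on $I$, with a jump at $y=0$.

\subsection{The limit shape}

\begin{lemma}\label{shape}
There is a convex decreasing function $\Phi$ on $(0,\infty)$, depending only on $W$, with
\begin{equation}\label{Phi}
\Phi(g)\asymp g^{-2}\quad(g\ge1),\qquad\Phi(g)=\log(1/g)+O(1)\quad(g\le1),
\end{equation}
such that the paths converge w.o.p., in $L^1(I)$ and uniformly in $t$, to the unique minimizer $\ga$ of
\[
J(\ga)=\int_0^1\!\!\int_I\Big(\tfrac12\ga_t^2+\Phi(\ga_y)\Big)dy\,dt,\qquad\ga(\cdot,0)=0,\quad\ga(\cdot,1)=f .
\]
Here $\ga$ is nondecreasing in $y$, and $\ga_y$ is its almost everywhere derivative.
\end{lemma}

\begin{proof}
Take $m$ independent bridges of $L$ steps, with vectors $u,u'$ of initial and final spacings. Let $Z_m(u,u')$ be the expectation of $e^{-\sum W}$, the sum running over interior times. It depends only on the spacings because the steps are Gaussian. It is increasing, symmetric in $u,u'$, and log-concave by Pr\'ekopa's theorem. Dropping one interaction shows that it is submultiplicative. Write $Z_m(g)$ when all spacings equal $g$, and put
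\[
\Phi_L(g)=\lim_m\frac{-\log Z_m(g)}{mL}=\sup_m\frac{-\log Z_m(g)}{mL}.
\]
Let $\Phi$ be the limit of these convex functions along some sequence $L\to\infty$.

Confining each bridge to a tube of radius $g/3$ gives the upper bounds in (\ref{Phi}). For the lower bounds, fix $L$. Up to a probability superexponentially small in $m$, every bridge stays within $mg/2$ of its chord, so the total width is at most $2mg$. Releasing the final points costs a factor $(C\sqrt L)^m$. For $g\le1$, the ordered configurations have volume at most $(Cg)^{m-1}m$ at each time. For $g\ge1$, there are at each time $m/5$ disjoint pairs of neighbors at distance at most $5g$. Each pair is out of order $\lceil g^2\rceil$ steps later with probability at least $c$. This proves (\ref{Phi}).

Let $\mathcal Z$ be the expectation of $e^{-\sum W}$ for independent bridges with the end points (\ref{targets}).

\emph{Lower bound on $\mathcal Z$.} There are competitors with finite $J$, such as $tf+t(1-t)y$. Take any one, mollify it, and add $\vr y$. This gives a smooth $\tilde\ga$ on $I\times[\vr,1-\vr]$ with $\tilde\ga_y\ge\vr$ and, by convexity, with almost no larger energy.

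On the two end layers, interpolate linearly to the end points, and keep each variable within a third of the local spacing of this interpolation. The cost is $o_\vr(1)N^2$. In between, at the times in $L\mathbb Z$, keep $x_i$ within $\eta$ of $N\tilde\ga-m^{-1/3}(i\bmod m)$. The cost is the kinetic energy, plus $O(N^2L^{-1}\log(L/\eta))$.

This choice separates the paths into blocks of $m$, at mutual distance about $m^{2/3}$. The law of a block has density at most $e^{C_Lm}$ with respect to free bridges. So for large $m$, with probability at least $\frac12$, all its paths stay within $m^{2/3}/4$ of their chords. Each block thus contributes at least $\frac12\exp(-mL\Phi_L(\tilde\ga_y-4\eta))$. Let $N,m,L\to\infty$ in this order, and then $\eta,\vr\to0$. We find
\[
\liminf N^{-2}\log\mathcal Z\ge\tfrac12\|f\|^2-\inf J .
\]

\emph{Upper bound.} By (C), the paths are w.o.p.\ within $N^{2/3}$ of their means. By the transport inequality and the lower bound just proved, the rescaled means have bounded kinetic energy. They are also monotone in $y$. So they have subsequential limits $\ga$ in $L^1(I)$, uniformly in $t$.

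Take $M$ consecutive paths. Cut them into windows of $m$ paths in all $m$ possible ways, and average. Submultiplicativity, concavity, symmetry and monotonicity give
\[
\log Z_M(u,u')\le\frac{M-m+1}m\log Z_m\Big(\frac{\sum u_i+\sum u_i'}{2(M-m+1)}\Big).
\]
Use this with $M=hN$ on each time interval of $L$ steps. By the exponential Chebyshev inequality for smooth linear statistics, the free bridges are close to $\ga$ at the times in $L\mathbb Z$ with probability at most $\exp(-\frac12N^2(\iint\ga_t^2-\|f\|^2-o(1)))$. Let $N\to\infty$, $h\to0$, $m\to\infty$ and $L\to\infty$. Fatou's lemma gives
\[
\limsup N^{-2}\log\mathcal Z\le\tfrac12\|f\|^2-J(\ga).
\]
Hence $\ga$ minimizes $J$. The minimizer is unique, since the kinetic energy is strictly convex.
\end{proof}

The functional $\mathcal E=\int_I\Phi(\ga_y)\,dy$ is convex and lower semicontinuous on $L^2(I)$. For its Moreau--Yosida approximations, the minimizers satisfy $\langle\ga_{ttt},\ga_t\rangle\ge0$. Hence $\int\chi^2\|\ga_{tt}\|^2\le4\int\chi'^2\|\ga_t\|^2$ for every cutoff $\chi(t)$. In the limit, $\ga_{tt}$ is square integrable locally in $t$, and $\ga_{tt}\in\pl\mathcal E(\ga)$; compare \cite[Ch.~V]{Ba}. Explicitly, for almost every $t$ there is a \emph{pressure} $p(\cdot,t)\ge0$ in $H^1_0(I)$ with
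\begin{equation}\label{EL}
\ga_{tt}=p_y,\qquad p\in-\pl\Phi(\ga_y),\qquad p=0\text{ on the singular part of }d\ga .
\end{equation}
Here $d\ga$ is the $y$-derivative as a measure. By (\ref{Phi}) and convexity,
\begin{equation}\label{eos}
p\asymp\ga_y^{-3}\quad(\ga_y\ge1),\qquad p\asymp\ga_y^{-1}\quad(\ga_y\le1).
\end{equation}
We will not need $\Phi$ to be smooth or strictly convex.

\subsection{A comparison principle for the spacings}

By a \emph{solution} on a rectangle we mean a bounded $\ga$, nondecreasing in $y$ and continuous in $t$ with values in $L^2$, which satisfies (\ref{EL}) with $p\ge0$ and with $p_y\in L^2$ locally in $t$. The pressure need not vanish on the sides.

\begin{lemma}\label{kato}
Let $\ga,\ga'$ be solutions on $(y_1,y_2)\times[t_1,t_2]$, with $p\le p'$ at $y_1$ and $y_2$. Then $\CN(t)=(d\ga'-d\ga)_+\big((y_1,y_2)\big)$ is convex on $[t_1,t_2]$.
\end{lemma}

\begin{proof}
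Put $\Delta=\ga-\ga'$ and $q=p-p'$. By (\ref{EL}), $q\,d\Delta\le0$. As $\vr\downarrow0$, $\CN$ is the increasing limit of the continuous functions
\[
\CN_\vr(t)=\max\Big\{\int\big(\Delta\varphi_y-\tfrac\vr2\varphi_y^2\big)dy:\ \varphi\in H_0^1,\ 0\le\varphi\le1\Big\}.
\]
The maximizer solves a double obstacle problem. It satisfies $\vr\varphi_{yy}=d\Delta$ where $0<\varphi<1$. It satisfies $0\le\vr\varphi_{yy}\le d\Delta$ where $\varphi=0$, and $d\Delta\le\vr\varphi_{yy}\le0$ where $\varphi=1$. Hence $q\varphi_{yy}\le0$. Moreover $\varphi_y(y_1)\ge0\ge\varphi_y(y_2)$. As a functional of $\Delta\in L^2$, $\CN_\vr$ is convex with the Lipschitz gradient $\varphi_y$. Therefore
\[
\CN_\vr''\ge\int\varphi_y\Delta_{tt}=\int\varphi_yq_y=\big[\varphi_yq\big]_{y_1}^{y_2}-\int q\varphi_{yy}\ge0 .\qedhere
\]
\end{proof}

Suppose $y_1<0<y_2$, and let $\CN_0$ be the mass of $(d\ga'-d\ga)_+$ away from $y=0$. Then $\CN_0$ is convex on time intervals of two kinds:
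\begin{itemize}
\item those on which $\ga'$ has no jump at $0$, since there $\CN_0=\CN$;
\item those on which $p(0,t)=0$, by the lemma applied to each side separately.
\end{itemize}
Consequently,
\begin{equation}\label{glue}
\parbox{0.82\textwidth}{if relatively open intervals of these two kinds cover $[t_1,t_2]$, and $\CN_0(t_1)=\CN_0(t_2)=0$, then $d\ga'\le d\ga$ away from $y=0$.}
\end{equation}

\subsection{The gap}

Put $G(t)=\ga(0+,t)-\ga(0-,t)$.

\begin{lemma}\label{gap}
The limit shape is bounded. There is a $t_0\in(0,1)$ with $G=0$ on $[0,t_0]$ and $G>0$ on $(t_0,1]$. On $[t_0,1]$, w.o.p., the path $k=\frac12$ stays above $\ga(0+,t)-o(1)$, and the path $k=-\frac12$ stays below $\ga(0-,t)+o(1)$.
\end{lemma}

\begin{proof}
The average $\bar\ga_h(t)=h^{-1}\int_0^h\ga\,dy$ is continuous on $[0,1]$. By (\ref{outlier}), $\ga(0+,\cdot)$ is at least the convex minorant of $\bar\ga_h$, minus $C\sqrt h$. This and the mirror bound show that $G>0$ near $t=1$. The same argument at the ends of $I$ shows that $\ga$ is bounded.

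Let $\ga^h$ be the limit shape of paths with labels in $(-h,h)$ which go from $0$ to $0$. Its pressure vanishes at $\pm h$, and its width is $O(\sqrt h)$ by Lemma \ref{width}. By Lemma \ref{kato}, $(d\ga-d\ga^h)_+((-h,h))$ is convex in $t$. Letting $h\to0$ shows that $G$ is convex. Since $G(0)=0$, its zero set is an interval $[0,t_0]$.

Suppose $t_0=0$. Then $p(0,t)=0$ for almost all $t$. By (\ref{EL}), $\ga(0-,\cdot)$ is concave, so $\ga\ge-Ct$ for $y>0$. Also $\int_0^{y_+}\ga\,dy$ is linear in $t$. Hence $\int_0^{y_+/2}\ga_y\,dy\le Ct$, and (\ref{eos}) gives $\int_0^{y_+}p\,dy\ge c/t$. But this integral is the second derivative of $\int_0^{y_+}(y_+-y)\ga\,dy$, which vanishes at $t=0$ and is at least $-Ct$. This is impossible, so $t_0>0$.

Finally, $\bar\ga_h''=p(h,\cdot)/h\ge0$ on $(t_0,1)$. Apply (\ref{outlier}) on $[t_0,1]$ with $\psi=\bar\ga_h-o_h(1)$. The condition at $t_0$ holds because $G(t_0)=0$. Then use (C), and let $h\to0$.
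\end{proof}

\subsection{Two barriers}

In this subsection and the next, time is measured from $t_0$, and $b=b(y,t)$ refers to the standard cusp.

\smallskip
\textbf{(i)} \emph{A lower bound on the spacings.} We construct an exact solution whose level curves are ellipses. Parametrize the graph $\{p\in-\pl\Phi(g)\}$ by $\tau=p-g\in\BR$. Then $p$ and $g$ are Lipschitz in $\tau$, with $\dot p\ge0\ge\dot g$. For $\nu,A_0>0$, solve
\[
\dot A_1=-\nu\dot gA_2,\qquad\dot A_2=\nu\dot pA_1,\qquad(A_1,A_2)(-\infty)=(A_0,0).
\]
Since $\int_{-\infty}^\tau p|\dot g|=\Phi(g)$, successive approximation converges, and
\begin{equation}\label{axes}
A_2\ge\nu A_0p,\qquad A_0\big(1+\nu^2\Phi(g)\big)\le A_1\le A_0e^{\nu^2\Phi(g)} .
\end{equation}
The ellipses
\[
t=t_c+A_1(\tau)\sin\nu v,\qquad y=A_2(\tau)\cos\nu v
\]
fill the complement of the segment $\Sigma=\{y=0,\ |t-t_c|\le A_0\}$. In each open quadrant they define $v,p,g$ as locally Lipschitz functions of $(y,t)$.

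The two differential equations say exactly that $v\,dt+g\,dy$ and $v\,dy+p\,dt$ are closed forms. Off $\Sigma$ this persists across the axes, where the traces agree almost everywhere. Let $\ga'$ be a primitive of the first form. Then $\ga'_y=g$ and $\ga'_{tt}=p_y$. Moreover
\[
v_t^2\le v_t^2-g_tp_t=v_tp_y-v_yp_t .
\]
The last expression is the Jacobian of $(v,p)$, which is locally integrable. So $\ga'$ is a solution on each side of $y=0$. Before $\Sigma$, and again after $\Sigma$, a branch of $v$ can be chosen for which it is a solution without jump.

For almost every $t$ the pressure of $\ga$ is bounded in $y$. By (\ref{eos}), we can thus choose $t_1<0<t_2$ and $g_0>0$ with $\ga_y\ge g_0$ at both times. Take $\Sigma=[\vr,\vr+t_2/2]$. By (\ref{axes}), for small $\nu$ the ellipses with $g\ge g_0$ lie between $t_1$ and $t_2$. So $\ga'_y\le\ga_y$ at these two times. The pressure of $\ga$ vanishes at the ends of $I$, and at $y=0$ for $t>0$. Hence (\ref{glue}) gives $\ga_y\ge\ga'_y$. Now let $\vr\to0$.

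Near the origin, by (\ref{Phi}), (\ref{eos}) and (\ref{axes}), an ellipse with $g=1/\beta$ contains the region $y^2\le c\beta^6(t+c\beta^2)$. By (\ref{cusp}), $y^2=\frac4{3\pi^2}b^6(t+b^2)$. So $(y,t)$ lies inside the ellipse with $\beta=Cb$. Near the origin, therefore,
\begin{equation}\label{lower}
\ga_y\ge c/b,\qquad p\le Cb^3 .
\end{equation}

\smallskip
\textbf{(ii)} \emph{An upper bound on the spacings.} Let $\ga^\flat$ be the limit shape of $2hN$ paths with $4N$ steps, split equally between the targets $\pm1$. Take $h$ so small that case (b) applies, and that $f$ has no other jump in $(-h,h)$.

Run any fixed number $i$ of steps of the first stage in Section \ref{iter}, and let $N\to\infty$. The relative errors $\dt_i$, and the relative changes of the frames, decay geometrically. Hence there are $t^\flat$, $\mu>0$ and affine functions $L_r$ with
\begin{equation}\label{flatcusp}
r^{-3}\big(\ga^\flat(r^4y,t^\flat+r^2t)-L_r(t)\big)\longrightarrow\mu\Gamma(y/\mu,t/\mu)\qquad(r\to0),
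\end{equation}
uniformly on bounded sets. By Lemma \ref{gap}, the gap of $\ga^\flat$ is open after $t^\flat$. This time is near the middle of the lifetime of $\ga^\flat$. So after a translation which makes $t^\flat=-\vr$, that lifetime contains the lifetime of $\ga$.

Apply (\ref{glue}) to the pair $(\ga^\flat,\ga)$ on $(-h,h)$. The pressure of $\ga^\flat$ vanishes at $\pm h$, and at $y=0$ for $t>-\vr$. The function $\ga$ has no jump at $0$ for $t<0$. At its initial and final times, $d\ga$ vanishes on $(-h,h)\setminus\{0\}$. Letting $\vr\to0$, we get
\begin{equation}\label{upper}
d\ga\le d\ga^\flat\qquad\text{for }0<|y|<h,\text{ with }t^\flat=0 .
\end{equation}

\subsection{Blowing up the tip}

Put $\ga_r(y,t)=r^{-3}(\ga(r^4y,r^2t)-L_r(t))$, with a new affine function $L_r$. By (\ref{EL}) and (\ref{lower}), smooth averages of $\ga_r$ in $y$ have locally bounded second derivatives in $t$. Choose $L_r$ so that one such average vanishes at $t=0$ and $t=1$. The increments in $y$ are controlled by (\ref{flatcusp}) and (\ref{upper}), and the two sides are joined for $t\le0$.

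Hence, along a sequence $r\to0$, we have $\ga_r\to\bar\ga$ uniformly on bounded sets. The limit is continuous on each closed half-plane $\pm y\ge0$ and has no jump for $t\le0$. Off the slit,
\begin{equation}\label{two}
c/b\le\bar\ga_y\le C/b .
\end{equation}
This rescaling corresponds to a frame with $T=\sqrt N$, to the radius $rN^{1/4}$, and to $\ell=1/r$. By Lemmas \ref{shape} and \ref{gap}, the paths $\hat X$ in this frame converge to $\bar\ga$ uniformly on bounded sets, w.o.p., when first $N\to\infty$ and then $r\to0$.

\begin{lemma}\label{liouville}
We have $\bar\ga(y,t)=x_1+v_1t+\mu_1\Gamma(y/\mu_1,t/\mu_1)$ for some constants $x_1$, $v_1$ and $\mu_1>0$.
\end{lemma}

\begin{proof}
Off the slit, $\Gamma$ solves
\begin{equation}\label{pde}
u_{tt}+\pi^2u_y^{-4}u_{yy}=0 .
\end{equation}
So do the functions $\tilde\Gamma$ obtained from $\mu\Gamma(y/\mu,t/\mu)$, $\mu\ne0$, by translations and by adding affine functions of $t$. Proposition \ref{comp}(i) provides comparison ensembles for all of them; for $\mu<0$ use the symmetry $(k,s,x)\mapsto(-k,-s,-x)$. By Lemma \ref{maxp}, $\bar\ga-\tilde\Gamma$ has no strict local extremum away from the two slits.

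One computes $\Gamma_{ty}>0$ and $\Gamma_{tt}/\Gamma_{ty}=3ab/\pi$. So the $\tilde\Gamma$ realize every second order Taylor polynomial with $u_y>0$ and $u_{ty}\ne0$ which is compatible with (\ref{pde}). It follows that $\bar\ga$ is a viscosity solution of (\ref{pde}).

On a small disc, (\ref{two}) allows us to truncate the coefficient so that the equation is uniformly elliptic. The Dirichlet problem with the boundary values of $\bar\ga$ has a smooth solution $u$ \cite[Theorem 12.5]{GT}. Comparison with the strict sub- and supersolutions $u\pm\vr t^2$ gives $\bar\ga=u$. So $\bar\ga$ is smooth off the slit.

Put
\[
\bar b=\pi/\bar\ga_y,\qquad\bar w=\bar\ga_t+i\bar b,\qquad R=t\bar w-\bar\ga,\qquad\omega=\bar\ga_y\,dy-i\bar b\,dt .
\]
(The bars do not denote conjugation.) Equation (\ref{pde}) says that $d\bar w\wedge\omega=0$, and we have $dR=t\,d\bar w-\omega$. So $\bar w$ and $R$ are holomorphic for the complex structure defined by $\omega$.

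For $\Gamma$, this structure is that of the half-plane $\im w>0$. By (\ref{two}), the two structures are quasiconformally equivalent. There is thus a quasiconformal self-map $w\mapsto\zeta$ of the half-plane, fixing $\infty$, such that $\bar w$ and $R$ are holomorphic in $\zeta$. This map extends to the boundary, and its inverse has polynomial growth \cite{Ah}.

The positive harmonic function $\im\bar w\asymp b$ vanishes on the real line. So $\bar w$ is an affine function of $\zeta$, and we may take $\zeta=\bar w$. Next, $\im R=t\im\bar w$ vanishes on the real line and has polynomial growth. So $R$ is a real polynomial in $\bar w$. For a polynomial of degree $l$, the set $\{\im R=0\}$ has $l-1$ ends at infinity in the half-plane. Here this set is $\{t=0\}$, which has two such ends. Hence $R$ is a cubic.

On the real line $R'=t$, which has minimum $0$. Thus $R=\mu_1(\bar w-v_1)^3-x_1$ with $\mu_1>0$. This determines $t$ and $\bar\ga$ as functions of $\bar w$. Finally $y$ is determined by $d\bar\ga=\bar\ga_t\,dt+\bar\ga_y\,dy$, together with $y=0$ on the real line. The result is (\ref{cusp}), up to the stated changes.
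\end{proof}

So $\bar\ga$ is the standard cusp of a frame with $T\asymp\sqrt N$. Given $\dt$, fix an $r$ in our sequence so small that the error is below $\dt$ and that $\ell\asymp1/r$ exceeds $\ell_0$. Theorem \ref{T2} then applies, with $r_0\asymp rN^{1/4}$. This proves Theorem \ref{T1}, apart from Lemma \ref{compact} and Proposition \ref{coupling}.\qed

\section{A compactness lemma}\label{S6}

\noindent\emph{Proof of Lemma \ref{compact}.} Take counterexamples $u_j$, with $\vr'\to0$ and with sets $\CQ_0$ increasing to a dense subset of $\CQ$. Then (\ref{approxmax}) holds with error $o(1)$ for every $q\in\CQ$, uniformly for $D$ in a compact subset of $\Omega$. Pass to a subsequence along which the graphs converge as closed sets. Let $u^*$ and $u_*$ be the upper and lower envelopes of the limit. It suffices to show that $u^*=u_*\in\CH$. Put $\mathcal A\varphi=b^{-1}\Delta(b\varphi)=\Delta\varphi+2\varphi_b/b$.

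\smallskip
\textbf{(i)} \emph{If $\varphi$ is smooth and $\mathcal A\varphi<0$ on a compact set, then, uniformly for $D$ in that set,}
\begin{equation}\label{super}
\max_D(u_j-\varphi)\le\max_{\pl D}(u_j-\varphi)+o(1).
\end{equation}
If not, there are sets $D_j$ with maximum points $z_j\to z$, at which the boundary maximum is exceeded by some $c>0$. Choose $\vr>0$ so that $\mathcal A(\varphi+\vr|w-z|^2)$ vanishes at $z$.

A real cubic can have any value and any derivative at a non-real point. So the functions $bq$, $q\in\CQ$, realize every harmonic second order Taylor polynomial at $z$. Hence some $q$ agrees with $\varphi+\vr|w-z|^2$ to second order there. For small $\rho$, consider $D_j\cap\{|w-z|<\rho\}$. The value of $u_j-q$ at $z_j$ exceeds its values on the boundary of this set by at least $\min(c,\vr\rho^2/2)-o(1)$. This contradicts (\ref{approxmax}).

By (\ref{super}) and its mirror image, $bu^*$ is subharmonic and $bu_*$ is superharmonic.

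\smallskip
\textbf{(ii)} Suppose that $J=u^*(z)-u_*(z)>0$ at some point $z$. Given $\vr>0$, take a small disc about $z$ near which $u_j\ge u_*(z)-\vr$ for large $j$. By (\ref{approxmax}) with $q=0$, there is a lattice path $\Pi_j$, from a site near $z$ to the circle, on which $u_j\ge u^*(z)-\vr$. Rescale the disc to the unit disc, with coordinates $(\xi,\eta)$. Rotate it so that, along a subsequence, the end of $\Pi_j$ tends to $(0,1)$. If the disc was small, the drift in $\mathcal A$ is now at most $1$.

Put $v_\pm=\pm\xi+\frac1{10}-8(\eta-\frac12)^2$, and let $E_\pm$ be the part of the disc where $v_\pm>0$. These sets stay away from $\{\eta\le0\}$ and from $(0,1)$. The set $E_+$ meets the circle only on the right, and $E_-$ only on the left. Both $v_\pm$ are at least $\frac3{100}$ on the disc $U$ of radius $\frac1{20}$ about $(0,\frac12)$.

A site of $U\setminus\Pi_j$ cannot be joined to the circle both within $E_+\setminus\Pi_j$ and within $E_-\setminus\Pi_j$, since the two paths together would separate the ends of $\Pi_j$. So for one of the two signs, its component $D$ has $\pl D\subset\Pi_j\cup\{v_\pm\le0\}$. For a large absolute constant $K$, the functions
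\[
\varphi_\pm=u_*(z)-\vr+Je^{-2K}\big(e^{Kv_\pm}-1\big)
\]
satisfy $\mathcal A\varphi_\pm>0$, and the relevant one is at most $u_j$ on $\pl D$. By (i), $u_*\ge u_*(z)-\vr+cJ$ on $U$, with $c$ absolute.

The mean value inequality for $bu_*$ on the whole disc now gives $u_*(z)\ge u_*(z)-\vr+c'J$. This is false for small $\vr$. Hence $u^*=u_*$, and the lemma follows.\qed

\section{An estimate for the distance to Brownian motions}\label{S7}

\noindent\emph{Proof of Proposition \ref{coupling}.} Put $\ell=\sqrt{N/n}$, which we may assume large, and
\[
\omega=\ell^{1/100},\qquad A=\ell/\omega,\qquad A'=\ell/\omega^4,\qquad L=\lceil\ell^2/\omega^{10}\rceil .
\]
By two applications of Markov's inequality, it suffices to find a coupling with
\begin{equation}\label{goal}
\BE\sum_i\max_s|x_i(s)-B_i(s)|^2\le Cn^2N/\omega .
\end{equation}
Add $Ai$ to both end points of the $i$-th path. By (M) this moves each path by at most $An=\sqrt{nN}/\omega$, so it is harmless.

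Cut $[0,N]$ into cells. The first and the last have length $nL$, and the others have lengths between $L$ and $2L$. The \emph{skeleton} consists of the positions at the cuts. As coordinates we use the increments over the cells, each divided by the square root of the length of its cell. The Wasserstein distance $\mathsf W_2$ refers to these coordinates $z$.

Let $\mu^{\rm w}$ and $\mu^{\rm B}$ be the laws of the two systems. Let $\nu^{\rm w}$ and $\nu^{\rm B}$ be the laws of independent walk bridges and independent Brownian bridges, conditioned to be ordered at the cuts only.

\smallskip
\textbf{(i)} \emph{Removing the interaction between the cuts.} We claim that in both cases
\begin{equation}\label{dens}
d\mu/d\nu\le e^{Cn^2/\omega}.
\end{equation}
Let $\phi(A)$ be the logarithm of the probability that independent bridges, with the shifts $Ai$, are ordered at the cuts. It is concave in $A$, by Pr\'ekopa's theorem. By (\ref{tube}), $0\ge\phi(A/2)\ge-CnN/A^2=-Cn^2\omega^2$. Hence
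\[
\phi(A)-\phi(A-A')\le C(A'/A)\,n^2\omega^2=Cn^2/\omega .
\]
Now $e^{\phi(A-A')}$ is the probability, with the shifts $Ai$, that all spacings at the cuts are at least $A'$. If in addition $\dev\le A'/3$ in every cell, the paths do not interact at all. By (\ref{tube}), this has conditional probability at least
\[
\exp\big(-Cn^2L/A'^2-Cn^2\omega^{10}e^{-c\omega^2}\big)\ge e^{-Cn^2/\omega}.
\]
This proves (\ref{dens}). The skeleton of $\nu$ is uniformly log-concave, so the transport inequality gives $\mathsf W_2(\mu,\nu)^2\le Cn^2/\omega$.

Let $d_i$ be the largest $\dev$ of the $i$-th path over all cells. Under $\nu$, given the skeleton, the $d_i$ are independent, and $\BE\exp(cd_i^2/(nL\omega))\le2$ by (\ref{tube}). So (\ref{dens}) and Jensen's inequality give
\begin{equation}\label{between}
\BE_\mu\sum_id_i^2\le Cn^3L\omega\le Cn^2N/\omega .
\end{equation}

\smallskip
\textbf{(ii)} \emph{A local limit estimate.} Let $e^{-U_M}$ be the density of a sum of $M$ steps, divided by $\sqrt M$. For all $z$,
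\begin{equation}\label{llt}
|U_M'(z)-z|\le C\big(M^{-1/6}+z^2M^{-1/2}\big).
\end{equation}
First let $z=0$. By the Berry--Esseen theorem, the distribution function differs from the Gaussian one by $O(M^{-1/2})$. Since $c\le U_M''\le C$, this difference has a bounded third derivative. By interpolation, its second derivative is $O(M^{-1/6})$, which gives the claim.

For general $z$, tilt the steps so that their mean is $z/\sqrt M$. The tilted laws have bounded third cumulants, so the tilt is $\vartheta=z/\sqrt M+O(z^2/M)$. The case $z=0$ for the tilted steps gives $U_M'(z)=\sqrt M\,\vartheta+O(M^{-1/6})$.

\smallskip
\textbf{(iii)} \emph{Brownian increments.} A Hermitian Brownian motion, conditioned on its final spectrum, is a matrix bridge to a random point of a unitary orbit. So at time $s=Nt$ the $B_i$ are the eigenvalues of
\[
(1-t)D_0+tUD_1U^*+\sqrt{nNt(1-t)}\,\mathrm{GUE}.
\]
Here $D_0,D_1$ are the diagonal matrices of the end points, and $U$ is an independent unitary matrix whose law does not depend on $t$. Weyl's inequality gives
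\[
|\pl_s\BE B_i(s)|\le C\sqrt{n/\min(s,N-s)} .
\]
Thus $|\BE z|\le C$ on the short cells, and $|\BE z|\le C\sqrt n$ on the two long ones. By log-concavity, each $z$ is sub-Gaussian about its mean. Summing (\ref{llt}) over all paths and cells,
\begin{equation}\label{fisher}
\BE_{\mu^{\rm B}}\sum|U_M'(z)-z|^2\le Cn^2\omega^{10}L^{-1/3}\le Cn^2/\omega .
\end{equation}

\smallskip
\textbf{(iv)} \emph{Changing the steps.} The functions $U_M'(z)-z$ are uniformly Lipschitz. By (i), therefore, (\ref{fisher}) also holds under $\nu^{\rm B}$. The skeletons of $\nu^{\rm B}$ and $\nu^{\rm w}$ live on the same convex set, and this sum bounds their relative Fisher information. The logarithmic Sobolev and transport inequalities for $\nu^{\rm w}$ give $\mathsf W_2(\nu^{\rm B},\nu^{\rm w})^2\le Cn^2/\omega$.

Altogether $\mathsf W_2(\mu^{\rm w},\mu^{\rm B})^2\le Cn^2/\omega$. By the Cauchy--Schwarz inequality, this gives (\ref{goal}) for the linear interpolations of the skeletons. The estimate (\ref{between}) then gives it for the paths themselves.\qed

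\end{document}
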